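\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[hidelinks]{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hyptwo}{\Omega\mathcal{M}_g(g-1,g-1)^{\mathrm{hyp}}}
\newcommand{\hypone}{\Omega\mathcal{M}_g(2g-2)^{\mathrm{hyp}}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[A short classification of algebraically primitive Teichm\"uller curves]{A short classification of algebraically primitive Teichm\"uller curves in $\hyptwo$}
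\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We give a short proof of Lee's theorem that, for $g\ge3$, the algebraically primitive Teichm\"uller curves in $\hyptwo$ are those of the regular $(4g+2)$-gons with $2g+1$ prime. We find the hyperelliptic branch points by solving a differential equation. The same argument settles $\hypone$ for every $g\ge3$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

When the Veech group of a translation surface $(X,\omega)$ of genus $g$ is a lattice, the $\mathrm{GL}^+(2,\R)$-orbit of $(X,\omega)$ is closed, and its image in $\mathcal M_g$ is a \emph{Teichm\"uller curve}. The traces of the Veech group generate a totally real field $K$ with $[K:\Q]\le g$. One calls the curve \emph{algebraically primitive} when equality holds. The component $\hyptwo$ consists of forms on hyperelliptic curves whose two zeros are exchanged by the hyperelliptic involution.

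In genus two there are infinitely many algebraically primitive curves with a double zero \cite{Cal04,McM03}, while the regular decagon gives the only one with two simple zeros \cite{McM06}. In each higher genus their number is finite \cite{EFW}; for $\hyptwo$ this goes back to M\"oller \cite{Mol08}. Winsor \cite{Winsor} determined the curves in this component for $g=3$, and Lee \cite{Lee} did so for all $g\ge3$. Lee's proof takes place at a cusp, where the nodes are roots of unity. It bounds the degree of their cyclotomic field, determines them by a case-by-case Fourier analysis on $\Z/N\Z$, and then recovers the order and the twists of the cylinders.

In this paper we work over a small disc in the interior of the curve. The Picard--Fuchs equations of two eigenforms combine into one partial differential equation. This forces all branch points to solve the same equation $(de/ds)^2=P_0(e)$, with $\deg P_0\le2$, and solving it gives the family explicitly. No cusp equations, Fourier analysis or cylinder decompositions are needed. Besides Veech's examples, we quote M\"oller's splitting and torsion theorems and the Harder--Narasimhan filtration of Yu--Zuo, on which Lee's proof also rests.

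\begin{theorem}[Lee \cite{Lee}]\label{thm:main}
Let $g\ge3$ and $p=2g+1$. If $p$ is prime, then the regular $2p$-gon with opposite sides identified generates an algebraically primitive Teichm\"uller curve in $\hyptwo$, and there is no other. If $p$ is not prime, there is none.
\end{theorem}

With minor changes the proof also gives the following.

\begin{theorem}\label{thm:minimal}
Let $g\ge3$. The algebraically primitive Teichm\"uller curves in $\hypone$ are that of the double regular $(2g+1)$-gon, if $2g+1$ is prime, and that of the regular $4g$-gon, if $g$ is a power of two.
\end{theorem}

For $g\ge5$, Theorem~\ref{thm:minimal} is due to Lee \cite{Lee2}. We know of no earlier proof for $g=3,4$. The case $g=3$ was conjectured by Bainbridge--M\"oller \cite[Example~14.4]{BM}.

\subsection{Strategy of proof}
\begin{itemize}
\item In Section~\ref{sec:HN}, we take the ratio of two eigenforms as the hyperelliptic coordinate. We show that the branch points satisfy $\dot e^{\,2}=P(e,t)$, where $P$ has degree at most two in $e$.
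\item In Section~\ref{sec:P}, we use a third eigenform to show that $P$ is independent of $t$ up to a factor.
\item In Section~\ref{sec:branch}, we solve the equation. Collisions of branch points force the phases of the solutions to be equally spaced.
\item In Section~\ref{sec:polygon}, we find the regular polygon in the resulting family, which proves Theorem~\ref{thm:main}.
\item In Section~\ref{sec:minimal}, we make the changes needed for Theorem~\ref{thm:minimal}.
\end{itemize}

\paragraph{\bf Sources of the ideas}
Locating the zeros of eigenforms by the Harder--Narasimhan filtration is an idea of Bainbridge--Habegger--M\"oller \cite{BHM}. Lee \cite{Lee,Lee2} applied it to obtain orthogonal polynomials at the cusps, and Lemma~\ref{lem:ell}(1) is an interior version of his orthogonality. Lemma~\ref{lem:ell}(3) has the form of Pearson's equation for classical orthogonal polynomials. Picard--Fuchs equations were used to construct Teichm\"uller curves by Bouw--M\"oller \cite{BoM}. The description of Veech's curves by Chebyshev polynomials, which we recover, is known \cite{Loc,BoM}. Recognizing a polygon from its rotational symmetry, as we do at the end, is also the last step of \cite{Lee2}.

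\subsection{The family over a Teichm\"uller curve}
Fix $g\ge3$ and an algebraically primitive curve $C$ generated by $(X,\omega)\in\hyptwo$. We view $C$ as a closed algebraic curve in the projectivized stratum. It is parametrized by the holomorphic family $X_t$, $t\in\HH$, where $X_t$ is the surface $X$ with the complex structure that makes
\[
\omega_0=\operatorname{Re}\omega+t\operatorname{Im}\omega
\]
holomorphic. All the groups $H^1(X_t,\C)$ are thus identified with $H=H^1(X,\C)$, which carries the intersection form $\langle\ ,\ \rangle$.

\begin{proposition}[M\"oller {\cite[\S2]{Mol06a}, \cite[\S3]{Mol06b}}]\label{prop:moller}
There is an orthogonal decomposition $H=\bigoplus_\sigma H_\sigma$ into $g$ planes, indexed by the embeddings $\sigma\colon K\to\R$, with the following properties.
\begin{itemize}
\item The plane $H_{\id}$ is spanned by $[\operatorname{Re}\omega]$ and $[\operatorname{Im}\omega]$, and the $H_\sigma$ are its Galois conjugates. Each is preserved by the affine group of $(X,\omega)$.
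\item Each $H_\sigma\cap H^{1,0}(X_t)$ is a line depending holomorphically on $t$.
\end{itemize}
Moreover, for every $t$ the difference of the two zeros of $\omega_0$ is torsion in $\operatorname{Jac}(X_t)$.
\end{proposition}

The nonzero elements of these lines are the \emph{eigenforms}. For a holomorphic family $\alpha$ of eigenforms, the class $[\alpha]$ is a holomorphic function of $t$ with values in one plane $H_\sigma$. Its Wronskian is
\[
W(\alpha)=\langle[\alpha],\partial_t[\alpha]\rangle .
\]

\section{Consequences of the Harder--Narasimhan filtration and torsion}\label{sec:HN}

\subsection{A hyperelliptic coordinate}

\begin{proposition}\label{prop:eigenforms}
Over some disc $\Delta\subset\HH$, we can complete $\omega_0$ to holomorphic families of eigenforms $\omega_0,\omega_1,\omega_2$, lying in three different planes, such that $\omega_j$ has order exactly $g-1-j$ at both zeros of $\omega_0$, each $W(\omega_j)$ is nowhere zero, and $W(\omega_1)=1$.
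\end{proposition}

\begin{proof}
In a model $y^2=f(x)$ of $X_t$ with $\omega_0=dx/y$, the forms of order at least $g-1-j$ at both zeros are the forms $q(x)\,dx/y$ with $\deg q\le j$. They make up a bundle $V_j$ of rank $j+1$. Yu--Zuo \cite[Proposition~5.5 and Theorem~5.6]{YZ} show that, over the compactification of a finite cover of $C$, the flag $V_0\subset\dots\subset V_{g-1}$ extends to the Harder--Narasimhan filtration of the Hodge bundle. The projections onto the eigenlines are flat, so they extend to endomorphisms of that bundle, and every endomorphism preserves the Harder--Narasimhan filtration. Hence each $V_j$ is a sum of eigenlines. Let $\omega_j$ generate the one that lies in $V_j$ but not in $V_{j-1}$.

If $W(\omega_j)$ vanished identically, the line $\C[\omega_j]\subset H_\sigma$ would be independent of $t\in\HH$, and hence invariant under the affine group. A Galois conjugate of it would be an invariant line in $H_{\id}$. This is impossible, as the Veech group is a lattice. So we may shrink $\Delta$ until no $W(\omega_j)$ has a zero, and then divide $\omega_1$ by $\sqrt{W(\omega_1)}$.
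\end{proof}

The function $x=\omega_1/\omega_0$ is a hyperelliptic coordinate on $X_t$. Its poles $\infty_\pm$ are the zeros of $\omega_0$. With $y=dx/\omega_0$, $u=1/y$ and $n=2g+2$, we have
\[
y^2=f(x,t)=c(t)\prod_{k=1}^n\bigl(x-e_k(t)\bigr),\qquad \omega_j=Q_j\,u\,dx,
\]
where $Q_0=1$, $Q_1=x$, and $Q_2$ has degree two in $x$. A prime denotes $\partial_x$, and a dot denotes $\partial_t$ at fixed $x$.

The forms $\partial_t^r(Q_ju)\,dx$ are odd under the hyperelliptic involution and have poles only at the Weierstrass points. In particular they have no residues. Along a loop, or a path from $\infty_-$ to $\infty_+$, that avoids these points, we may differentiate under the integral sign. Thus the integral of $\partial_t^r(Q_ju)\,dx$ is the $r$-th derivative of the integral of $\omega_j$.

\subsection{The differential equation}

\begin{proposition}\label{prop:pde}
There are a holomorphic function $\lambda(t)$ and a polynomial $P(x,t)$ of degree at most two in $x$ such that
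\begin{equation}\label{eq:pde}
\ddot u=(Pu)''+\lambda\,(xu)'.
\end{equation}
\end{proposition}

\begin{proof}
By definition, $\partial_t^2[\omega_0]=0$. Differentiating $W(\omega_1)=1$ gives $\langle[\omega_1],\partial_t^2[\omega_1]\rangle=0$. Both classes lie in one symplectic plane, so $\partial_t^2[\omega_1]=-\lambda[\omega_1]$ for a holomorphic function $\lambda$.

The integrals from $\infty_-$ to $\infty_+$ satisfy the same two equations. Indeed, by the torsion theorem, for each $t$ there is $\gamma\in H_1(X,\Q)$ with
\[
\int_{\infty_-}^{\infty_+}\omega_j=\int_\gamma\omega_j,\qquad j=0,1.
\]
Some $\gamma$ serves for uncountably many $t$, and therefore for all $t\in\Delta$.

It follows that there are meromorphic functions $G_0,G_1$ on $X_t$, vanishing at both points $\infty_\pm$, with
\[
G_0'=\ddot u,\qquad G_1'=x(\ddot u+\lambda u).
\]
They are odd under the hyperelliptic involution, so $P=y\,(xG_0-G_1)$ is a rational function of $x$. It satisfies
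\begin{equation}\label{eq:first}
(Pu)'=G_0+xG_0'-G_1'=G_0-\lambda xu,
\end{equation}
and differentiating once more gives \eqref{eq:pde}.

It remains to locate the poles of $P$. Near $e_k$ we have $\ddot u=O((x-e_k)^{-5/2})$, so $G_0=O((x-e_k)^{-3/2})$. By \eqref{eq:first}, $Pu=O((x-e_k)^{-1/2})$. Thus $P$ has no finite pole. At infinity, $u$ and $\ddot u$ are $O(x^{-n/2})$. Since the $G_j$ vanish there, $xG_0$ and $G_1$ are $O(x^{2-n/2})$. Hence $P=O(x^2)$.
\end{proof}

\begin{corollary}\label{cor:ode}
Put $w_k=\dot e_k/f'(e_k)$. Then
\begin{equation}\label{eq:ode}
\dot e_k^{\,2}=P(e_k),\qquad
\frac{dw_k}{dt}=-\frac{\frac12P'(e_k)+\lambda e_k}{f'(e_k)} .
\end{equation}
In particular, by interpolation, $P$ is holomorphic in $t$.
\end{corollary}

\begin{proof}
Write $e=e_k$ and $z=x-e$, and expand $u=az^{-1/2}+bz^{1/2}+\cdots$, where $a^2=1/f'(e)$. Up to terms of order $z^{-1/2}$,
\begin{align*}
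\ddot u&=\tfrac34a\dot e^2\,z^{-5/2}
 +\bigl(\dot a\dot e+\tfrac12a\ddot e-\tfrac14b\dot e^2\bigr)z^{-3/2},\\
(Pu)''+\lambda(xu)'&=\tfrac34aP(e)\,z^{-5/2}
 -\bigl(\tfrac14aP'(e)+\tfrac12\lambda ae+\tfrac14bP(e)\bigr)z^{-3/2}.
\end{align*}
The leading terms give the first equation. The terms containing $b$ then cancel. Multiplying what remains by $2a$ gives the second equation, because $w_k=a^2\dot e$.
\end{proof}

\section{The polynomial \texorpdfstring{$P$}{P}}\label{sec:P}

This section removes the dependence of $P$ on $t$.

\begin{theorem}\label{thm:P}
We have $P(x,t)=\lambda(t)P_0(x)$, where $P_0\in\C[x]$ is a nonzero polynomial of degree at most two and $\lambda\not\equiv0$.
\end{theorem}

Since $n\ge7$, the residue theorem for $q\,dx/f$ on $\Pone$ gives
\begin{equation}\label{eq:lagrange}
\sum_k\frac{q(e_k)}{f'(e_k)}=0\qquad\text{whenever }\deg q\le5.
\end{equation}
For each $t\in\Delta$, define a linear functional on $\C[x]$ by
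\[
\ell(q)=\sum_kw_k\,q(e_k).
\]

\begin{lemma}\label{lem:ell}
The functional $\ell$ has the following properties.
\begin{enumerate}
\item The bilinear form $\ell(q_1q_2)$ is nondegenerate on polynomials of degree at most two.
\item If $q\in\C[x]$ and $\deg q\le4$, then $\ell(q)$ is independent of $t$.
\item If $q\in\C[x]$ and $\deg q\le3$, then $\ell(Pq')=\lambda\,\ell(xq)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $0\le i,j\le2$. By Riemann's bilinear relation, $\langle[\omega_i],\partial_t[\omega_j]\rangle$ is a fixed nonzero constant times the sum of the residues of $(\int\omega_i)\,\partial_t(Q_ju)\,dx$, where $\int\omega_i$ is a local primitive. In the notation of Corollary~\ref{cor:ode}, the two factors begin at $e_k$ with
\[
2aQ_i(e_k)\,z^{1/2}\qquad\text{and}\qquad \tfrac12a\dot e_kQ_j(e_k)\,z^{-3/2}\,dz.
\]
The residue on $X_t$ is therefore $2w_kQ_i(e_k)Q_j(e_k)$. So $\ell(Q_iQ_j)$ is a nonzero multiple of $\langle[\omega_i],\partial_t[\omega_j]\rangle$. This pairing vanishes for $i\ne j$, as the planes are orthogonal, and it equals $W(\omega_j)\ne0$ for $i=j$. Finally, $Q_0,Q_1,Q_2$ is a basis of the polynomials of degree at most two.

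(2) By \eqref{eq:ode} and \eqref{eq:lagrange},
\[
\frac{d}{dt}\ell(q)=\sum_k\frac{\bigl(Pq'-(\frac12P'+\lambda x)q\bigr)(e_k)}{f'(e_k)}=0 .
\]

(3) By the same two formulas, $\sum_kw_k\dot e_kq(e_k)=\sum_k(Pq)(e_k)/f'(e_k)=0$. We differentiate the left side. From \eqref{eq:ode} and the derivative of $\dot e_k^{\,2}=P(e_k)$ we get
\[
\dot w_k\dot e_k=-\bigl(\tfrac12P'(e_k)+\lambda e_k\bigr)w_k,\qquad
w_k\ddot e_k=\tfrac12P'(e_k)w_k+\frac{\dot P(e_k)}{2f'(e_k)},\qquad
w_k\dot e_k^{\,2}=P(e_k)w_k .
\]
Hence
\[
0=\ell(Pq'-\lambda xq)+\frac12\sum_k\frac{(\dot Pq)(e_k)}{f'(e_k)},
\]
and the last sum is zero by \eqref{eq:lagrange}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
By (1), there is a unique $P_0$ of degree at most two with $\ell(P_0q')=\ell(xq)$ for $q=x,x^2,x^3$. By (2), it does not depend on $t$. By (3) and (1), $P=\lambda P_0$. If $P$ were identically zero, then all $\dot e_k$ would vanish, and so would $\ell$, contrary to (1).
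\end{proof}

\section{Determination of the branch points}\label{sec:branch}

Shrink $\Delta$ so that $\lambda$ has no zero and $ds=\sqrt\lambda\,dt$ defines a coordinate $s$. The velocities $v_k=de_k/ds$ then satisfy
\begin{equation}\label{eq:motion}
v_k^2=P_0(e_k).
\end{equation}
Call $e_k$ \emph{fixed} if it is constant, and \emph{moving} otherwise. A fixed branch point is a root of $P_0$. A moving one satisfies $d^2e_k/ds^2=\frac12P_0'(e_k)$, which is linear with constant coefficients. So the $e_k$ extend to $n$ distinct entire functions of $s$. The goal of this section is the following.

\begin{theorem}\label{thm:branch}
After constant affine changes of $x$ and $s$, the moving branch points are
\[
2\cos\Bigl(s+\frac{2\pi k}{m}\Bigr),\qquad k\in\Z/m\Z,
\]
for some $m$, and the fixed ones lie in $\{2,-2\}$.
\end{theorem}

\subsection{Collisions and symmetries}
We say that $e_k$ \emph{collides} at $s_0\in\C$ if $e_k(s_0)=e_i(s_0)$ for some $i\ne k$.

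\begin{lemma}\label{lem:collision}
Suppose that $v_k(s_0)$ and $v_l(s_0)$ are nonzero. If $e_k$ collides at $s_0$, then so does $e_l$.
\end{lemma}

\begin{proof}
Let $\Pi_k=\prod_{i\ne k}(e_k-e_i)$. The function $R=v_k\Pi_l/(v_l\Pi_k)$ is meromorphic on $\C$ and equals $w_k/w_l$ on $\Delta$. By \eqref{eq:ode} and Theorem~\ref{thm:P},
\[
\frac1R\frac{dR}{ds}=\frac{\frac12P_0'(e_l)+e_l}{v_l}-\frac{\frac12P_0'(e_k)+e_k}{v_k}
\]
on $\Delta$, and hence on $\C$. The right side is holomorphic at $s_0$, so $R$ has neither a zero nor a pole there. Thus $\Pi_k(s_0)=0$ implies $\Pi_l(s_0)=0$.
\end{proof}

\begin{lemma}\label{lem:symmetry}
If an affine map $h$ of the $x$-line preserves the set of branch points for all $s$, then $h=\id$.
\end{lemma}

\begin{proof}
The map $h$ lifts to a family of automorphisms $\tilde h$ of $X_t$ with $\tilde h^*\omega_0=\zeta\omega_0$ for a constant $\zeta$. The induced map on $H$ is rational, symplectic and independent of $t$. As $t$ varies the classes $[\omega_0]$ span $H_{\id}$, so $\tilde h^*$ is the scalar $\zeta$ on this symplectic plane. Hence $\zeta=\pm1$. By Galois conjugation, $\tilde h^*=\zeta$ on every $H_\sigma$. Therefore $\tilde h$ preserves $x=\omega_1/\omega_0$.
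\end{proof}

\subsection{Solving the equation}

\begin{lemma}\label{lem:simple}
The polynomial $P_0$ has a simple root.
\end{lemma}

\begin{proof}
Otherwise $P_0=(\alpha x+\beta)^2$. Let $h_s$ be the flow of $(\alpha x+\beta)\partial_x$. It is a one-parameter group of affine maps with at most one fixed point, and it is transitive on the remaining points. By \eqref{eq:motion}, there are finite sets $S_+$ and $S_-$ such that the moving branch points are the $h_s(\xi)$ with $\xi\in S_+$ and the $h_{-s}(\eta)$ with $\eta\in S_-$. Their velocities never vanish. Both sets are nonempty, since otherwise all $X_t$ would be isomorphic.

Given $\xi\in S_+$ and $\eta\in S_-$, choose $s_0$ with $h_{2s_0}(\xi)=\eta$. The two corresponding branch points collide at $s_0$. By Lemma~\ref{lem:collision}, all moving branch points collide at $s_0$. Each can only meet a moving point of the opposite type, so $h_{2s_0}(S_+)=S_-$. In particular, $S_-$ has at least $(n-1)/2>1$ elements. A second choice of $\eta$ gives $h_{2s_1}\ne h_{2s_0}$ with $h_{2s_1}(S_+)=S_-$. Then $h_{2s_1-2s_0}\ne\id$ preserves $S_+$ and $S_-$ and commutes with the flow. This contradicts Lemma~\ref{lem:symmetry}.
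\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branch}]
By Lemma~\ref{lem:simple}, affine changes of $x$ and $s$ turn \eqref{eq:motion} into $v^2=4e$ or $v^2=4-e^2$. The nonconstant solutions are the functions $E(s+\theta)$ with \emph{phase} $\theta\in A$, where respectively
\[
E(s)=s^2,\quad A=\C,\qquad\text{or}\qquad E(s)=2\cos s,\quad A=\C/2\pi\Z .
\]
In both cases, for $\alpha,\beta\in A$, we have $E(\alpha)=E(\beta)$ exactly when $\alpha=\pm\beta$, and $\alpha$ is a critical point of $E$ exactly when $2\alpha=0$. Let $\Theta\subset A$ be the set of phases of the moving branch points. It has $m\ge n-2\ge3$ elements.

We claim that, for distinct $\theta,\theta'\in\Theta$, the reflection
\[
\rho_{\theta,\theta'}(\vartheta)=\theta+\theta'-\vartheta
\]
preserves $\Theta$. Choose $s_0$ with $2s_0=-\theta-\theta'$ in $A$. The points with phases $\theta$ and $\theta'$ collide at $s_0$, and their velocities there are nonzero because $\theta\ne\theta'$. Now let $\vartheta\in\Theta$. If $E(s+\vartheta)$ has zero velocity at $s_0$, then $2(s_0+\vartheta)=0$, so $\rho_{\theta,\theta'}(\vartheta)=\vartheta$. Otherwise it collides at $s_0$, by Lemma~\ref{lem:collision}. By \eqref{eq:motion}, the point it meets also has nonzero velocity, so that point has a phase $\vartheta'\ne\vartheta$ in $\Theta$. Then $s_0+\vartheta'=-(s_0+\vartheta)$, that is, $\vartheta'=\rho_{\theta,\theta'}(\vartheta)$. This proves the claim.

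Given distinct $\theta',\theta''\in\Theta$, pick a third phase $\theta$. The composition $\rho_{\theta,\theta'}\circ\rho_{\theta,\theta''}$ is the translation by $\theta'-\theta''$. Thus $\Theta$ is invariant under translation by all of its differences, so it is a coset of a subgroup of order $m$ in $A$. As $\C$ has no such subgroup, we are in the second case, and $\Theta$ is a coset of $\frac{2\pi}{m}\Z$. A translation of $s$ finishes the proof.
\end{proof}

\section{Identification of the Veech polygons}\label{sec:polygon}

\begin{proposition}\label{prop:limit}
The curve $C$ contains the point
\[
y^2=x(x^{2g+1}-1),\qquad \omega=dx/y .
\]
\end{proposition}

\begin{proof}
Suppose that the integer $m$ of Theorem~\ref{thm:branch} is even. Since $n=2g+2$ is even, either both or neither of $\pm2$ are fixed branch points. Then $x\mapsto-x$ preserves the set of branch points, contrary to Lemma~\ref{lem:symmetry}. Hence $m=2g+1$, and there is exactly one fixed branch point.

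The $e_k(s)$ are distinct for $s$ outside a discrete set $\Sigma\subset\C$. The curves $y^2=\prod_k(x-e_k(s))$ with the forms $dx/y$ define a holomorphic map from the connected set $\C\setminus\Sigma$ to the projectivized stratum. It sends an open set into the closed algebraic curve $C$, so its whole image lies in $C$. Now multiply $x$ by $\exp(-is)$ and let $\operatorname{Im}s\to-\infty$. The moving branch points tend to the $m$-th roots of unity, and the fixed one tends to $0$. The limit is the stated point, and it lies in $C$ because $C$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p=2g+1$, prime or not. The regular $2p$-gon with opposite sides identified lies in $\hyptwo$. Its hyperelliptic involution is the half-turn, and its Weierstrass points are the center and the $p$ midpoints of sides. Rotation by $\pi/p$ induces an automorphism of order $p$ of the quotient $\Pone$. This automorphism fixes the images of the center and of the vertices, which we place at $0$ and $\infty$, and it permutes the other $p$ branch points cyclically. So the polygon is the curve $y^2=x(x^p-1)$ with a multiple of $dx/y$. By Proposition~\ref{prop:limit}, every algebraically primitive curve in $\hyptwo$ is generated by this polygon.

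Veech \cite{Vee89,Vee92} showed that the polygon does generate a Teichm\"uller curve, with trace field $\Q(\cos(\pi/p))$. This field has degree $\varphi(p)/2$, where $\varphi$ is Euler's function. The degree equals $g$ if and only if $p$ is prime.
\end{proof}

\section{The component with one zero}\label{sec:minimal}

\begin{proof}[Proof of Theorem~\ref{thm:minimal}]
Let $C$ be algebraically primitive in $\hypone$. The decomposition of $H$ in Proposition~\ref{prop:moller} holds in every stratum. By \cite[Theorem~1.2]{BHM}, the eigenforms can be ordered so that $\omega_j$ has order $2g-2-2j$ at the zero of $\omega_0$. With this in place of the first paragraph of the proof of Proposition~\ref{prop:eigenforms}, we obtain the same model $y^2=f(x,t)$, now with $n=2g+1$. There is a single point at infinity, so $G_0$ and $G_1$ can be made to vanish there without any torsion theorem. Since $n\ge7$, the rest of Sections~\ref{sec:HN}--\ref{sec:branch} is unchanged. In Theorem~\ref{thm:branch}, the number of fixed branch points is zero, one or two.

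Suppose that it is two. Let $T$ be the polynomial with $T(2\cos\theta)=2\cos m\theta$, so that $(x^2-4)T'^2=m^2(T^2-4)$. The fibers of our family are the curves $y^2=(x^2-4)(T(x)-2\cos ms)$. The map $(x,y)\mapsto(\xi,\eta)=(T(x),\,yT'(x)/m)$ sends such a fiber to the elliptic curve
\[
\eta^2=(\xi^2-4)(\xi-2\cos ms),
\]
and it pulls $d\xi/\eta$ back to $m\,dx/y$. So $H_{\id}$ is defined over $\Q$, contrary to Proposition~\ref{prop:moller}.

In the other two cases, the limit taken in Proposition~\ref{prop:limit} shows that $C$ contains $dx/y$ on $y^2=x^{2g+1}-1$ or on $y^2=x(x^{2g}-1)$. These are the double regular $(2g+1)$-gon and the regular $4g$-gon. They generate Teichm\"uller curves with trace fields $\Q(\cos\frac{\pi}{2g+1})$ and $\Q(\cos\frac{\pi}{2g})$ \cite{Vee89,Vee92}. The first field has degree $g$ exactly when $2g+1$ is prime, and the second exactly when $g$ is a power of two.
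\end{proof}

\begin{thebibliography}{99}

\bibitem{BHM} M.~Bainbridge, P.~Habegger and M.~M\"oller, \emph{Teichm\"uller curves in genus three and just likely intersections in $\mathbf G_m^n\times\mathbf G_a^n$}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{124} (2016), 1--98.

\bibitem{BM} M.~Bainbridge and M.~M\"oller, \emph{The Deligne--Mumford compactification of the real multiplication locus and Teichm\"uller curves in genus 3}, Acta Math. \textbf{208} (2012), 1--92; numbering as in arXiv:0911.4677.

\bibitem{BoM} I.~Bouw and M.~M\"oller, \emph{Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. (2) \textbf{172} (2010), 139--185.

\bibitem{Cal04} K.~Calta, \emph{Veech surfaces and complete periodicity in genus two}, J. Amer. Math. Soc. \textbf{17} (2004), 871--908.

\bibitem{EFW} A.~Eskin, S.~Filip and A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. (2) \textbf{188} (2018), 281--313.

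\bibitem{Lee} M.~Lee, \emph{Complete classification of algebraically primitive Teichm\"uller curves in $\hyptwo$}, arXiv:2609.24587 (2026).

\bibitem{Lee2} M.~Lee, \emph{Algebraically primitive Teichm\"uller curves in $\hypone$}, arXiv:2609.26903 (2026).

\bibitem{Loc} P.~Lochak, \emph{On arithmetic curves in the moduli spaces of curves}, J. Inst. Math. Jussieu \textbf{4} (2005), 443--508.

\bibitem{McM03} C.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. \textbf{16} (2003), 857--885.

\bibitem{McM06} C.~McMullen, \emph{Teichm\"uller curves in genus two: torsion divisors and ratios of sines}, Invent. Math. \textbf{165} (2006), 651--672.

\bibitem{Mol06a} M.~M\"oller, \emph{Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. \textbf{19} (2006), 327--344.

\bibitem{Mol06b} M.~M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. \textbf{165} (2006), 633--649.

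\bibitem{Mol08} M.~M\"oller, \emph{Finiteness results for Teichm\"uller curves}, Ann. Inst. Fourier \textbf{58} (2008), 63--83.

\bibitem{Vee89} W.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989), 553--583.

\bibitem{Vee92} W.~Veech, \emph{The billiard in a regular polygon}, Geom. Funct. Anal. \textbf{2} (1992), 341--379.

\bibitem{Winsor} K.~Winsor, \emph{Uniqueness of the Veech 14-gon}, arXiv:2210.09702 (2022).

\bibitem{YZ} F.~Yu and K.~Zuo, \emph{Weierstrass filtration on Teichm\"uller curves and Lyapunov exponents}, J. Mod. Dyn. \textbf{7} (2013), 209--237.

\end{thebibliography}
\end{document}
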